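# THE FROBENIUS STRUCTURE OF LOCAL COHOMOLOGY IN LARGE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Enescu and Hochster proved that the top local cohomology module of an F-pure Gorenstein local ring has finitely many Frobenius-stable submodules. We determine these submodules when the ring is the reduction of a normal ring of characteristic zero modulo a large prime: they correspond to the unions of formal branches of log canonical centers. More generally, wherever the reduction of a log pair is sharply F-pure, its centers of F-purity are exactly the reductions of the log canonical centers. No conjecture on ordinary primes is assumed. We also prove that the F-signatures of the reductions of a klt singularity are bounded away from zero, which answers a question of Carvajal-Rojas, Schwede and Tucker. Corresponding bounds hold for rational singularities and for the F-splitting ratio.

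## 1. INTRODUCTION

Apart from Weyl algebras, the rings considered here are commutative and Noetherian. The letter $p$ stands for a prime, $q$ for a power $p^e$, and $k$ for an algebraically closed field of characteristic zero. If $(T,\mathfrak m)$ is local of characteristic $p$, Frobenius acts on each $H^i_{\mathfrak m}(T)$, and a submodule that it carries into itself is called F-*stable*. Enescu and Hochster [EH] proved that there are only finitely many such submodules when $T$ is F-pure and Gorenstein, and Ma [Ma] removed the Gorenstein hypothesis. The proof in [EH] rests on a theorem, due also to Sharp [Sh], that the annihilators of the F-stable submodules form a finite set when Frobenius acts injectively.

Our aim is to identify these submodules when $T$ comes from characteristic zero by reduction modulo a large prime, and to bound the size of the Frobenius action on them independently of that prime. The top of the lattice is well understood. Simplicity of the top local cohomology corresponds to rational singularities [Sm2], [Ha1], [MeS], and the tight closure of zero is described by a multiplier ideal [Ha2], [Sm3]. Further down, Schwede [Sc1] showed that log canonical centers reduce to centers of F-purity, and so give F-stable submodules. The obstacle to a converse is that a new center might move with $p$. Along a log canonical center, Frobenius is governed by Hasse invariants (see [DS]), whose degrees grow with $p$ and whose zeros need not come from any subvariety in characteristic zero. For related comparisons, which concern F-purity or F-nilpotence of the ring as a whole, see [MuS], [Ta2] and [DW].

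In §3 we show that, in large characteristic, nothing moves. For an arbitrary finitely generated $k$-algebra there is one finite set of prime ideals with the following property. In almost every reduction, every F-stable submodule of local cohomology on which Frobenius acts injectively has as its annihilator an intersection of reductions of these primes. See Theorem (3.4).

The main result of §4 is the converse of Schwede's theorem. *Let $(X,\Delta)$ be a log pair over $k$. In almost every reduction, and at every point where the reduction is sharply F-pure, the centers of F-purity are exactly the reductions of the log canonical centers.* See Theorem (4.3). In the normal quasi-Gorenstein case this gives a complete description of the finite lattice of [EH, Theorem 3.7]; see Corollary (4.4).

In §5 we prove lower bounds that are uniform in $p$. Carvajal-Rojas, Schwede and Tucker [CST] asked whether the F-signatures of the reductions of a klt singularity stay away from zero. Special cases were obtained by Takagi and Yamaguchi [TY] and by Liu and Pande [LP]. *Theorem (5.1) gives an affirmative answer in every dimension.* It also bounds from below the F-rational signature for rational singularities, and the F-splitting ratio of the F-pure reductions of a normal quasi-Gorenstein ring.

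The method is to reduce differential equations modulo $p$ and to use the fact that the Cartier operator kills derivatives. This idea goes back to Igusa's proof that the supersingular polynomial has simple roots. It appears in the work of Mustață, Takagi and Watanabe [MTW] on Bernstein–Sato polynomials, and the connection between differential operators and Frobenius splitting is developed in [Sm1] and [BJN].

We do not prove that a log canonical singularity has infinitely many F-pure reductions, nor that the invariants in §5 converge as $p\to\infty$.

## 2. NOTATION AND TERMINOLOGY

**Discussion 2.1: reduction modulo $p$.** Any finite collection of objects of finite type over $k$ is defined over a finitely generated $\mathbb Z$-subalgebra $A\subseteq k$. A homomorphism $A\to\kappa=\overline{\mathbb F}_p$ then gives *reductions*, denoted by a subscript $\kappa$. A statement holds *for almost all $\kappa$* if it holds for all such homomorphisms once $A$ is large enough. Equivalently, it holds for the geometric closed fibers over a dense open subset of the base of a fixed model. In particular, finitely many $p$ may be discarded.

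We use the standard results on spreading out without comment [EGA, §9]. For almost all $\kappa$, reduction preserves integrality, normality, smoothness, dimensions, irreducible components, closures of images, inclusions and non-inclusions, and orders of vanishing along given divisors. By generic freeness it commutes with any given Ext module of finitely generated modules.

Throughout, $S=k[x_1,\dots,x_n]$, and $D=S\langle\partial_1,\dots,\partial_n\rangle$ is the Weyl algebra, with order filtration $D_{\le r}$. We write $D_\kappa$ for the Weyl algebra over $\kappa$; it contains no divided powers.

**Discussion 2.2: the Cartier operator.** An additive map $\psi$ is $p^{-e}$-*linear* if $\psi(g^qw)=g\psi(w)$. On a smooth variety of dimension $d$ over $\kappa$, the Cartier operator $C$ is a $p^{-1}$-linear endomorphism of the space of rational $d$-forms. It kills exact forms and commutes with étale pullback.

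For a prime divisor $G$ and a rational $d$-form $w$, put $\alpha_G(w)=\operatorname{ord}_G(w)+1$. The formula for $C$ in local coordinates gives

$$\alpha_G(Cw)\ \ge\ \alpha_G(w)/p. \tag{2.2.1}$$

**Discussion 2.3: pairs and their centers.** A *log pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier. A *log canonical center*, or *lc center*, is the center of a divisor of log discrepancy zero, provided that the pair is log canonical at its generic point. We count $X$ itself as an lc center. A log resolution shows that there are finitely many lc centers, and that every component of the non-lc locus is the center of a divisor of negative log discrepancy.

Our questions are local, so suppose that $X=\operatorname{Spec}R$ and that there is a rational $N$-canonical form $\eta$ with $\operatorname{div}\eta=-N\Delta$. Over a finite extension $K'$ of $k(X)$ we can write $\eta=u^N$, with $u$ a rational form of top degree. If $G$ is a divisor on a model of $K'$, centered on $X$, then $\alpha_G(u)$ is a positive multiple of the log discrepancy of the induced divisor over $X$. If $\Delta=0$ and $\omega_R$ is free, we take $N=1$, so that $\omega_R=Ru$.

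After reduction, choose $e\ge1$ with $N\mid q-1$. The section $\eta^{(1-q)/N}$ defines the usual $p^{-e}$-linear map $\phi:R_\kappa\to R_\kappa$ attached to $\Delta_\kappa$ [Sc2]. It is characterized by

$$C^e(gu)=\phi(g)\,u. \tag{2.3.1}$$

An ideal $J$ is *compatible* if $\phi(J)\subseteq J$. The pair is *sharply F-pure* at a prime $Q$ if $\phi(R_\kappa)\not\subseteq Q$. Such a prime is a *center of F-purity* if it is compatible [Sc1], [Sc2].

The following is known from [HW] and [Sc1].

**Lemma 2.4.** *For almost all $\kappa$, the reduction of the prime ideal of each lc center is compatible, and the pair is nowhere sharply F-pure on the reduction of the non-lc locus.*

**Proof.** By (2.2.1) and (2.3.1),

$$\operatorname{ord}_G\phi(g)\ \ge\ \operatorname{ord}_G(g)/q-(1-1/q)\,\alpha_G(u).$$

Let $Q$ be the center of $G$. If $\alpha_G(u)=0$, this gives $\phi(Q)\subseteq Q$. If $\alpha_G(u)<0$, it gives $\phi(R_\kappa)\subseteq Q$. Only finitely many divisors $G$ are needed. ∎

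**Discussion 2.5: duality.** We recall some standard facts; see [Ly, §4] and [BB]. Let $R=S/I$ and $E_0=\operatorname{Ext}^{n-i}_{S_\kappa}(R_\kappa,\omega_{S_\kappa})$. This module has a $p^{-1}$-linear operator $C$. Its completion at a maximal ideal $\mathfrak m$, with this operator, is the Matlis dual of $H^i_{\mathfrak m}(R_\kappa)$ with its Frobenius action. An F-stable submodule $V$ corresponds to a quotient of $\widehat E_0$ to which $C$ descends and which has the same annihilator as $V$. Frobenius is injective on $V$ if and only if $C$ is surjective on that quotient.

The Cartier operator on the Čech complex of $\omega_{S_\kappa}$ induces an operator $C$ on $H^{n-i}_{I}(\omega_{S_\kappa})$. The natural map from $E_0$ to this module commutes with $C$, and its kernel is killed by a power of $C$. If $R_\kappa$ is a normal domain of dimension $i$, then $E_0=\omega_{R_\kappa}$ is the module of forms that are regular in codimension one, and $C$ is the operator of (2.2).

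**Discussion 2.6: numerical invariants.** Let $T=(R_\kappa)_{\mathfrak m}$ be a domain of dimension $d$, with $\mathfrak m$ maximal. Let $I_e$ consist of the elements that every $p^{-e}$-linear map $T\to T$ sends into $\mathfrak m T$, and let $a_e(T)$ be the length of $T/I_e$. The F-*signature* is $s(T)=\lim a_e/q^d$.

If $T$ is F-pure, then $\bigcap_e I_e$ is the *splitting prime* [AE]. If $\delta$ is its dimension, the F-*splitting ratio* is $\lim a_e/q^\delta$. Both limits exist [Tu], [BST]. When $\omega_T$ is free, $\phi^e$ generates the $p^{-e}$-linear maps, so that $I_e=\{g:\phi^e(gT)\subseteq\mathfrak mT\}$. In that case the splitting prime is the largest proper compatible ideal.

**Discussion 2.7: holonomic modules.** We use right $D$-modules, and the following facts from [HTT, Chapter 3]. The characteristic variety of a holonomic module has dimension at most $n$. Holonomicity is preserved by subquotients, direct images and inverse images. In particular, $H^j_I(\omega_S)$ is holonomic. A holonomic module on a smooth variety is $\mathcal O$-coherent on a dense open set.

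It follows that if $M$ is holonomic and $P\subseteq S$ is prime, then $\{v\in M: vP=0\}$ has finite rank over $S/P$. Indeed, on the smooth locus of $V(P)$ this module is the zeroth cohomology of the inverse image $i^!M$.

## 3. DIFFERENTIAL EQUATIONS AND ANNIHILATORS OF F-STABLE SUBMODULES

The result of this section applies to any holonomic system. We begin by saying what it means to solve such a system in characteristic $p$.

**Definition 3.1.** A *system* is a holonomic right $D$-module $M$ together with finitely many elements $v_i$. Put $E=\sum v_iS$. The *relations* of the system are the tuples $(L_i)$ in $D$ with $\sum v_iL_i=0$. They form a finitely generated right $D$-module, and we fix finitely many generators for it.

A *Cartier solution* over $\kappa$ is a family of $p^{-1}$-linear maps $\psi_i$ from $S_\kappa$ to some $S_\kappa$-module, such that $\sum\psi_i\circ L_i=0$ for the reduction of each generating relation. Any given relation then holds for all Cartier solutions over almost all $\kappa$.

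The $p^{-1}$-linear maps with the given target form a right $D_\kappa$-module under precomposition. Inside it we put $E_\kappa=\sum\psi_iS_\kappa$. For an ideal $\mathfrak a$ of $S_\kappa$, let $\Psi(\mathfrak a)=\sum\psi_i(\mathfrak a)$, which is a submodule of the target. Taking images of maps, we see that

$$E_\kappa h\subseteq(E_\kappa\mathfrak a)D_\kappa\quad\Longrightarrow\quad h\Psi(S_\kappa)\subseteq\Psi(hS_\kappa)\subseteq\Psi(\mathfrak a). \tag{3.1.1}$$

A prime $P$ of $S$ is *critical* for the system if there is no $h\notin P$ with $Eh\subseteq(EP)D$. A prime $Q$ of $S_\kappa$ is *critical* for a Cartier solution if there is no $h\notin Q$ with $h\Psi(S_\kappa)\subseteq\Psi(Q)$.

**Example 3.2.** (a) Let $M=H^j_I(\omega_S)$, and let the $v_i$ be the images of generators of $\operatorname{Ext}^j_S(S/I,\omega_S)$. The generating relations hold in the corresponding local cohomology module over $A$, once $A$ is large enough. They therefore hold in $H^j_I(\omega_{S_\kappa})$.

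On that module $C(v\partial_l)=0$ for all $v$ and $l$, since exact forms are killed. Hence $C(vLg)=C(v\cdot L(g))$ for $L\in D_\kappa$ and $g\in S_\kappa$. It follows that $\psi_i(g)=C(v_ig)$ is a Cartier solution for almost all $\kappa$.

(b) Let $U$ be a smooth affine variety of dimension $d$ with a morphism to $\mathbb A^n$, and let $u\in\Omega^d(U)$. Give $\Omega^\bullet(U)\otimes_SD$ the differential

$$\nabla(w\otimes L)=dw\otimes L+\sum_l(dx_l\wedge w)\otimes\partial_lL .$$

Its top cohomology $M$ is a direct image of $\omega_U$, and so is holonomic. Take the class of $u\otimes1$ as the only $v_i$.

A relation is an equation $u\otimes L=\nabla(\sum_\beta w_\beta\otimes\partial^\beta)$. It implies that $L(g)u=d(\sum_\beta\partial^\beta(g)w_\beta)$ for all $g$, in every characteristic. Thus $\psi(g)=C(gu)$ is a Cartier solution for almost all $\kappa$.

The main result of this section is the following.

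**Theorem 3.3.** *A system has only finitely many critical primes. For almost all $\kappa$, every prime that is critical for some Cartier solution over $\kappa$ is the reduction of one of them.*

**Proof.** Filter $ED$ by the modules $ED_{\le r}$. Let $\sigma_1,\dots,\sigma_t\in S[\xi_1,\dots,\xi_n]$ be generators of the annihilator of the associated graded module, homogeneous in $\xi$. Their zero set $\mathcal C\subseteq T^*\mathbb A^n$ has dimension at most $n$.

Let $\sigma$ be one of these generators, of degree $r$, and let $L\in D_{\le r}$ have symbol $\sigma$. Then $v_iL\in ED_{\le r-1}$ for every $i$. Altogether these are finitely many relations. So they hold for all Cartier solutions over almost all $\kappa$, and we may assume that $p$ exceeds every $r$ that occurs.

Let $z\in S_\kappa$ be arbitrary, and work in $E_\kappa D_\kappa/(E_\kappa z)D_\kappa$. If $v$ is killed by $z$, then $vL'z=v[L',z]$ for every operator $L'$. Repeating this, we find that $vL'z^r=0$ when $L'$ has order less than $r$, while

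$$vLz^r=r!\,v\,\sigma(x,dz).$$

Multiply the relations above on the right by $z^r$. Since $r!$ is invertible, we obtain

$$E_\kappa\,\sigma(x,dz)\subseteq(E_\kappa z)D_\kappa .$$

Now let $Q$ be critical for a Cartier solution. By (3.1.1), $\sigma_j(x,dz)\in Q$ for all $j$ and all $z\in Q$. At a smooth point of $V(Q)$, the differentials of the elements of $Q$ fill the conormal space. Therefore $\mathcal C_\kappa$ contains the conormal bundle of the smooth locus of $V(Q)$.

This bundle is irreducible of dimension $n$, so its closure is a component of $\mathcal C_\kappa$. Consequently $Q=P_\kappa$, where $V(P)$ is the closure of the image in $\mathbb A^n$ of one of the finitely many components of $\mathcal C$. The same argument over $k$ shows that the critical primes of the system are among these $P$.

If one of these $P$ is not critical, then $Eh\subseteq(EP)D$ for some $h\notin P$. This again amounts to finitely many relations. By (3.1.1), $P_\kappa$ is not critical for any Cartier solution over almost all $\kappa$. ∎

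We can now control the finite set of annihilators in the theorem of Enescu–Hochster and Sharp.

**Theorem 3.4.** *Let $R$ be a finitely generated $k$-algebra. There is a finite set $\mathcal P$ of primes of $R$ such that the following holds for almost all $\kappa$. Let $\mathfrak m$ be a maximal ideal of $R_\kappa$, and let $V\subseteq H^i_{\mathfrak m}(R_\kappa)$ be an F-stable submodule on which Frobenius acts injectively. Then $\operatorname{Ann}_{R_\kappa}V$ is an intersection of primes $P_\kappa$ with $P\in\mathcal P$.*

**Proof.** Write $R=S/I$. Let $\mathcal P$ consist of the critical primes of the systems in (3.2a), for $0\le j\le n$. These primes contain $I$, since $EI=0$.

By [EH, Proposition 3.5], $\operatorname{Ann}V$ is radical, and each of its minimal primes is the annihilator of an F-stable submodule of $V$. So assume that the annihilator of $V$ in $S_\kappa$ is a prime $Q$. By Theorem (3.3), it suffices to show that $Q$ is critical for the solution in (3.2a), with $j=n-i$.

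Let $E_0$ be as in (2.5), and let $K$ be the kernel of its map to local cohomology. Choose $l$ with $C^l(K)=0$. If $Q$ is not critical, there is $h\notin Q$ with

$$hC(E_0)\subseteq C(QE_0)+K.$$

This inclusion persists after completion. Let $W$ be the quotient of $\widehat E_0$ dual to $V$. Then $QW=0$ and $C(W)=W$, so $hW$ lies in the image of $\widehat K$. Hence

$$hW=hC^l(W)=C^l(h^{p^l}W)=0.$$

This contradicts $\operatorname{Ann}W=Q$. ∎

## 4. CENTERS OF F-PURITY AND LOG CANONICAL CENTERS

Theorem (3.3) leaves finitely many candidates for the centers of F-purity. To exclude those that are not lc centers, we need a functional equation of Bernstein–Sato type. Its roots are estimated on a resolution, as in the work of Kashiwara [Ka] and Lichtin [Li]. Since we allow forms with poles, we give a complete proof.

**Proposition 4.1.** *Let $X=\operatorname{Spec}R$ be an affine variety over $k$ of dimension $d$. Let $K'$ be a finite extension of $k(X)$, let $u$ be a nonzero rational $d$-form over $K'$, and let $0\ne c\in R$. Suppose that $\alpha_G(u)>0$ for every divisor $G$ on a model of $K'$ that is centered on $X$ and has $\operatorname{ord}_Gc>0$. Then there is $\varepsilon>0$ such that, for almost all $\kappa$,*

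$$C(c^aR_\kappa u)=C(R_\kappa u)\qquad\text{for all integers } 0\le a\le\varepsilon p .$$

**Proof.** Embed $X$ as a closed subvariety of $\mathbb A^n$, and lift $c$ to $S$. Choose a smooth affine model $U\to X$ of $K'$ on which $u$ is regular and $c$ is a unit. Choose a smooth $Y\supseteq U$, projective over $X$, such that $Y\setminus U$ is a simple normal crossing divisor $G=\sum G_i$. Put $m_i=\operatorname{ord}_{G_i}c$ and $\alpha_i=\alpha_{G_i}(u)$. By hypothesis, $\alpha_i\ge1$ whenever $m_i>0$.

For a divisor $B=\sum b_iG_i$ with integer coefficients, consider the complex of sheaves of right $D[s]$-modules

$$\mathcal K^\bullet(B)=\Omega_Y^\bullet(\log G)(-B)\otimes_SD[s],$$

with differential

$$\nabla(w\otimes L)=dw\otimes L+\Big(\frac{dc}{c}\wedge w\Big)\otimes sL+\sum_l(dx_l\wedge w)\otimes\partial_lL .$$

Let $\mathcal H(B)=\mathbb H^d(Y,\mathcal K^\bullet(B))$. This is a finitely generated $D[s]$-module. Indeed, $D[s]$ is Noetherian and free over $S$, and the cohomology of a coherent sheaf on $Y$ is finitely generated over $S$.

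We claim that $m_is+b_i$ kills the cokernel of $\mathcal H(B+G_i)\to\mathcal H(B)$. Take local coordinates adapted to $G$, with $G_i$ defined by $y=0$, and let $\xi=y\,\partial/\partial y$. Modulo $y$, this logarithmic vector field does not depend on the coordinates. So contraction with $\xi$ is a globally defined operator $\iota$ on $\mathcal K^\bullet(B)/\mathcal K^\bullet(B+G_i)$.

On this quotient the Lie derivative along $\xi$ is multiplication by $b_i$. Moreover, $\iota(dc/c)\equiv m_i$ and $\iota(dx_l)\equiv0$ modulo $y$. Cartan's formula gives $\iota\nabla+\nabla\iota=m_is+b_i$ on the quotient. This proves the claim.

Now take $B=\sum\alpha_iG_i$ and $\mathcal H=\mathcal H(B)$. The rule $t(w\otimes L(s))=cw\otimes L(s+1)$ is an isomorphism of complexes from $\mathcal K^\bullet(B)$ onto its subcomplex $\mathcal K^\bullet(B+\operatorname{div}c)$. It induces a $D$-linear operator $t$ on $\mathcal H$ with $t(hs)=t(h)(s+1)$. Passing from $B$ to $B+\operatorname{div}c$ one component at a time, the claim gives

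$$\mathcal H\,b_0(s)\subseteq t\mathcal H,\qquad\text{where}\quad b_0(s)=\prod_i\prod_{j=0}^{m_i-1}(m_is+\alpha_i+j).$$

By iteration, $b_0(s)b_0(s+1)\cdots b_0(s+l)$ carries $\mathcal H$ into $t^{l+1}\mathcal H$.

The form $u$ is a global section of $\Omega^d_Y(\log G)(-B)$, so it defines a class $[u]\in\mathcal H$. Let $\mathcal N=[u]D[s]$. Then $t\mathcal N=[u]cD[s]\subseteq\mathcal N$. The submodules $\{h: t^lh\in\mathcal N\}$ increase with $l$, and so stabilize. For large $l$ we therefore have $t^{l+1}\mathcal H\cap\mathcal N\subseteq t\mathcal N$. It follows that

$$[u]\,b(s)=[u]\,c\,L(s)$$

for some $L(s)\in D[s]$. Here $b(s)$ is a product of factors $ms+j$ with $m$ and $j$ positive integers.

Restrict this equation to the affine variety $U$. It becomes

$$u\otimes b(s)-cu\otimes L(s)=\nabla\Big(\sum_\beta w_\beta(s)\otimes\partial^\beta\Big),$$

with finitely many $w_\beta(s)\in\Omega^{d-1}(U)[s]$. This identity holds over almost all $\kappa$. For $g\in S_\kappa$ and an integer $a\ge0$, it gives

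$$b(a)\,c^ag\,u-c^{a+1}L(a)(g)\,u=d\Big(c^a\sum_\beta\partial^\beta(g)\,w_\beta(a)\Big).$$

Apply $C$. If $p\nmid b(a)$, we conclude that $C(c^aR_\kappa u)=C(c^{a+1}R_\kappa u)$.

Finally, choose $\varepsilon$ with $\varepsilon m<1$ for every factor $ms+j$ of $b$. For large $p$ and $0\le a\le\varepsilon p$, every $ma+j$ lies strictly between $0$ and $p$. The result follows by induction on $a$. ∎

**Corollary 4.2.** *In the setting of (2.3), suppose that $(X,\Delta)$ is log canonical and that $c\in R$ vanishes identically on no lc center. Then the conclusion of Proposition (4.1) holds for $u$ and $c$.*

**Proof.** Every $\alpha_G(u)$ is nonnegative. If it is zero, the center of $G$ is an lc center, and so $\operatorname{ord}_Gc=0$. ∎

We come to the main theorem of this section.

**Theorem 4.3.** *Let $(X,\Delta)$ be a log pair over $k$. For almost all $\kappa$, a point of the scheme $X_\kappa$ at which $(X_\kappa,\Delta_\kappa)$ is sharply F-pure is a center of F-purity if and only if it is the generic point of the reduction of an lc center of $(X,\Delta)$.*

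**Proof.** By taking a finite affine cover, we may work in the setting of (2.3), with $R=S/I$. Lemma (2.4) gives one implication. For the other, consider the system (3.2b) attached to $u$ on a smooth affine model of $K'$. Its Cartier solution has $\Psi(\mathfrak a)=C(\mathfrak au)$.

Let $Q$ be a center of F-purity. We claim that $Q$ is critical. If not, $hC(R_\kappa u)\subseteq C(Qu)$ for some $h\notin Q$. By (2.3.1),

$$h\phi(R_\kappa)u=C^{e-1}\big(h^{p^{e-1}}C(R_\kappa u)\big)\subseteq C^e(Qu)=\phi(Q)u\subseteq Qu .$$

This is impossible, because $\phi(R_\kappa)\not\subseteq Q$.

By Theorem (3.3), $Q=P_\kappa$ with $P$ in a fixed finite set of primes of $R$. By Lemma (2.4), the pair is log canonical at $P$. It remains to exclude each of the finitely many such $P$ that does not define an lc center.

Fix such a $P$. Choose $f\notin P$ so that the pair is log canonical on $\operatorname{Spec}R_f$, and every lc center meeting this open set contains $V(P)$. The primes of these centers are strictly contained in $P$. By prime avoidance, some $c\in P$ lies in none of them.

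Apply Corollary (4.2) over $R_f$, with $a=1$. For almost all $\kappa$, the modules $C(cR_\kappa u)$ and $C(R_\kappa u)$ agree after inverting $f$. Since $c\in P_\kappa$ and $f\notin P_\kappa$, the prime $P_\kappa$ is not critical. Hence it is not a center of F-purity. ∎

Recall that a normal domain is *quasi-Gorenstein* if its canonical module is locally free. For such a ring, lc centers refer to the pair with $\Delta=0$.

**Corollary 4.4.** *Let $R$ be a normal quasi-Gorenstein domain of dimension $d$, finitely generated over $k$. For almost all $\kappa$ the following holds. Let $\mathfrak m$ be a maximal ideal at which $R_\kappa$ is F-pure, let $\widehat R$ be the completion at $\mathfrak m$, and let $H=H^d_{\mathfrak m}(R_\kappa)$. Then the F-stable submodules of $H$ are exactly the modules $\operatorname{Ann}_HJ$, where $J$ is an intersection of minimal primes of ideals $P_\kappa\widehat R$, and $P$ runs through the primes of the lc centers.*

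Thus the lattice of F-stable submodules is the lattice of unions of formal branches, at $\mathfrak m$, of the reductions of the lc centers.

**Proof.** We may assume that $\omega_R$ is free. By (2.5), the F-stable submodules of $H$ are the $\operatorname{Ann}_HJ$ with $J$ a compatible ideal of $\widehat R$. By [EH, Proposition 3.5], compatible ideals are radical and their minimal primes are compatible. So it suffices to identify the compatible primes. By Lemma (2.4), the minimal primes of each $P_\kappa\widehat R$ are among them.

Conversely, let $\mathfrak Q$ be a compatible prime of $\widehat R$. Its contraction $Q$ to $R_\kappa$ is compatible. By Theorem (4.3), $Q=P_\kappa$ for an lc center $V(P)$.

Let $(T',\mathfrak n)$ be the localization of $\widehat R/Q\widehat R$ at $\mathfrak Q$. It is a local ring of a formal fiber, and so is regular. The map induced by $\phi$ on the fraction field of $R_\kappa/Q$ is nonzero, so it generates the $p^{-1}$-linear maps of that field. By base change, the induced map on $T'$ generates the $p^{-1}$-linear maps of $T'$.

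Since $T'$ is regular, every nonzero element is sent to a unit by some $p^{-e}$-linear map. As $\mathfrak n$ is compatible, it must be zero. Thus $\mathfrak Q$ is minimal over $Q\widehat R$. ∎

**Example 4.5.** Small primes have to be excluded. Let $f=xyz+x^2+y^3+z^5$. Over $k$ the origin is a rational double point of type $E_8$, and so is not an lc center. In characteristic $2$ we have $f\equiv xyz$ modulo $(x^2,y^2,z^2)$. By Fedder's criterion the hypersurface is F-pure at the origin, and the origin is a center of F-purity.

## 5. UNIFORM POSITIVITY

A normal variety $X$ is of *klt type* if some log pair $(X,\Delta)$ is klt. In this section we prove the following.

**Theorem 5.1.** *Let $R$ be a normal domain of dimension $d$, finitely generated over $k$. In each case below there is $\varepsilon>0$ such that the assertion holds for almost all $\kappa$ and all maximal ideals $\mathfrak m$ of $R_\kappa$. We write $T=(R_\kappa)_{\mathfrak m}$.*

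(a) *If $\operatorname{Spec}R$ is of klt type, then $s(T)\ge\varepsilon$.*

(b) *If $R$ has rational singularities, then $T\cdot F^e(\eta)$ has length at least $\varepsilon q^d$ for every nonzero $\eta\in H^d_{\mathfrak m}(T)$ and every $e\ge1$.*

(c) *If $R$ is quasi-Gorenstein and $T$ is F-pure, then the splitting prime of $T$ is the reduction of the prime of an lc center $Z$, the smallest one whose reduction passes through $\mathfrak m$. Moreover, $a_e(T)\ge\varepsilon q^{\dim Z}$ for all $e\geq 1$. In particular, the F-splitting ratio is at least $\varepsilon$.*

In (b), take $\eta$ to be the class of an element $z$ modulo a parameter ideal $J$, with $z\notin J$. The length in question is that of $T/(J^{[q]}:z^q)$. So (b) gives $e_{HK}(J)-e_{HK}(J+zT)\ge\varepsilon$, and the F-rational signature of [HY] is at least $\varepsilon$.

For (a) and (b), write $R=S/I$. Choose $f_1,\dots,f_{n-d}\in I$, and number the variables, so that

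$$c=\det(\partial f_i/\partial x_j)_{j>d}$$

is nonzero in $R$. For almost all $\kappa$, the ring $R_\kappa$ is a domain of dimension $d$ in which $c\neq0$.

**Lemma 5.2.** *For such a $\kappa$, let $\mathfrak a$ be an ideal of $R_\kappa$ that is stable under all $R_\kappa^{\,q}$-linear endomorphisms of $R_\kappa$. If $0\le\nu<q$ and $c^{2\nu}\notin\mathfrak a$, then*

$$\dim_\kappa R_\kappa/\mathfrak a\ \ge\ \binom{\nu+d}{d}\ \ge\ \frac{(\nu+1)^d}{d!}.$$

**Proof.** Write $x'=(x_1,\dots,x_d)$, and let $x''$ denote the other variables. Let $J'$ and $J''$ be the Jacobian matrices of $f$ with respect to $x'$ and $x''$. For vectors of indeterminates $t$ and $y$, Taylor's formula over $R_\kappa$ gives

$$f(x'+c^2t,\ x''+cy)=cJ''\Big(y+\operatorname{adj}(J'')\big(J't+\Theta(t,y)\big)\Big),$$

where every term of $\Theta$ has degree at least two. By successive approximation, the expression in the large parentheses vanishes for some $y$ with entries in $(t)R_\kappa[[t]]$.

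We obtain a homomorphism $\theta:S_\kappa\to R_\kappa[[t]]$ that kills the $f_i$ and lifts the quotient map. By the Jacobian criterion, every $g\in I_\kappa$ has $hg\in(f_1,\dots,f_{n-d})$ for some $h\notin I_\kappa$. Since $\theta(h)\ne0$ and $R_\kappa[[t]]$ is a domain, $\theta(g)=0$. Thus $\theta$ is defined on $R_\kappa$.

Let $\theta_\beta(g)$ be the coefficient of $t^\beta$ in $\theta(g)$. We have $\theta(g^q)\equiv g^q$ modulo $(t_1^q,\dots,t_d^q)$. So $\theta_\beta$ is $R_\kappa^{\,q}$-linear when $|\beta|<q$.

Let $g\in\kappa[x']$ be a nonzero polynomial of degree at most $\nu$, and let $\lambda x'^\beta$ be a term of highest degree. Then $\theta_\beta(g)=\lambda c^{2|\beta|}$. Since $c^{2\nu}\notin\mathfrak a$, it follows that $g\notin\mathfrak a$. The polynomials of degree at most $\nu$ therefore inject into $R_\kappa/\mathfrak a$. ∎

**Proof of Theorem 5.1(a).** Let $X=\operatorname{Spec}R$, and let $(X,\Delta)$ be klt. Choose a rational number $0<\tau<1$ such that $(X,\Delta+\tau\operatorname{div}c)$ is klt. By Takagi's theorem [Ta1], the reductions of a klt pair are strongly F-regular for almost all $\kappa$. In particular, at every $\mathfrak m$ we have $c^{\lfloor\tau(q-1)\rfloor}\notin I_e$ for infinitely many $e$.

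By its definition, $I_e\cap R_\kappa$ is stable under $R_\kappa^{\,q}$-linear endomorphisms. Apply Lemma (5.2) with $\nu=\lfloor\tau(q-1)/2\rfloor$. Letting $e\to\infty$, we get the explicit bound

$$s(T)\ \ge\ \frac{\tau^d}{2^d\,d!}.\qquad ∎$$

**Proof of Theorem 5.1(b).** Since $R$ has rational singularities, the elements of $\omega_R$ are regular on every resolution. So Proposition (4.1) applies to $c$ and to each of finitely many generators of $\omega_R$. By [Ha1] and [MeS], $R_\kappa$ is F-rational for almost all $\kappa$, and hence $C$ is surjective on $\omega=\omega_{R_\kappa}$.

Thus there is $0<\varepsilon_1<1$ such that $C(c^a\omega)=\omega$ for $a=\lfloor\varepsilon_1p\rfloor$ and almost all $\kappa$. Iterating gives

$$C^e\big(c^{a(1+p+\dots+p^{e-1})}\omega\big)=\omega .$$

For large $p$ the exponent is at least $\varepsilon_1q/2$. Put $\nu=\lfloor\varepsilon_1q/4\rfloor$. By duality, $c^{2\nu}F^e(\eta)\ne0$.

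The annihilator of $F^e(\eta)$ consists of the $g$ with $g\otimes\eta=0$ in $F^e_*R_\kappa\otimes H^d_{\mathfrak m}(T)$. It is therefore stable under $R_\kappa^{\,q}$-linear endomorphisms. By Lemma (5.2), its colength is at least $(\varepsilon_1q/4)^d/d!$. ∎

Part (c) needs another idea. Vector fields on an lc center need not lift to $X$, because the singularity transverse to the center can vary in moduli. We use instead the connection that a holonomic system induces along the center.

**Proposition 5.3.** *Consider a system as in (3.1). Let $P\subseteq S$ be a prime such that $S/P$ is a finite extension of the polynomial ring $k[x_1,\dots,x_\delta]$. There are $c\in S\setminus P$ and $r\ge1$ such that the following holds for all Cartier solutions over almost all $\kappa$. If $0\neq g\in\kappa[x_1,\dots,x_\delta]$ has degree $\nu$ and $r\nu<p$, then*

$$\Psi(c^{r\nu}S_\kappa)\subseteq\Psi(gS_\kappa+P_\kappa).$$

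**Proof.** The partial derivatives of $k[x_1,\dots,x_\delta]$ extend to the fraction field of $S/P$. Clearing denominators and lifting, we find $c_0\notin P$ and derivations $\theta_1,\dots,\theta_\delta$ of $S$ that preserve $P$, such that $\theta_i(g)\equiv c_0\partial_i(g)$ modulo $P$ for $g\in k[x_1,\dots,x_\delta]$. We shall repeatedly use the identity

$$v\theta_iz=vz\theta_i+v\,\theta_i(z)\qquad(z\in S). \tag{5.3.1}$$

In $M/(EP)D$, let $W_l$ be the $S$-span of the elements $v_j\theta_{i_1}\cdots\theta_{i_h}$ with $h\le l$. By (5.3.1), $W_l$ is killed by $P$. By (2.7), the ranks of the $W_l$ over $S/P$ are bounded. Hence $W_rc_1\subseteq W_{r-1}$ for some $r\ge1$ and some $c_1\notin P$. This amounts to finitely many relations, so it holds for Cartier solutions over almost all $\kappa$.

Let $W$ be the module defined like $W_{r-1}$, but inside the quotient of $E_\kappa D_\kappa$ by $(E_\kappa g+E_\kappa P_\kappa)D_\kappa$. Let $J\subseteq S_\kappa$ be its annihilator. By (5.3.1), $J$ contains $P_\kappa$. Also, if $v$ is killed by $g^l$, then $v\theta_i$ is killed by $g^{l+1}$. So $g^r\in J$.

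Let $z\in J$, and let $v$ be one of the given generators of $W$. Then $v\theta_ic_1\in W$. Multiplying (5.3.1) by $c_1$ shows that $v\,c_1\theta_i(z)=0$. Thus $J$ is stable under each derivation $c_1\theta_i$.

Put $c_2=c_0c_1$. For $h\in\kappa[x_1,\dots,x_\delta]$ we have, modulo $P_\kappa$,

$$c_2\,c_1\theta_i(c_2^{2l}h)\equiv c_2^{2l+2}\partial_i(h)+2l\,c_1\theta_i(c_2)\,c_2^{2l}h .$$

So $c_2^{2l}h\in J$ implies $c_2^{2l+2}\partial_i(h)\in J$. Since $g^r$ has degree $r\nu<p$, one of its partial derivatives of order $r\nu$ is a nonzero constant. Hence $c_2^{2r\nu}\in J$. Take $c=c_2^2$ and apply (3.1.1). ∎

**Proof of Theorem 5.1(c).** The description of the splitting prime follows from (2.6) and Theorem (4.3). There are finitely many lc centers. So we may fix one, $Z=V(P)$, of dimension $\delta$, and consider only the F-pure points $\mathfrak m$ whose splitting prime is $P_\kappa$.

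By Lemma (2.4), such a point avoids the reduction of the non-lc locus. It also avoids the reduction of every lc center that does not contain $Z$. Remove these closed sets and pass to a finite affine cover. We may now assume that $X=\operatorname{Spec}R$ is log canonical, that every lc center contains $Z$, and that $\omega_R=Ru$. Then $C(gu)=\phi(g)u$. The case $\delta=0$ is immediate, so let $\delta>0$.

Embed $X$ in $\mathbb A^n$, and let $\overline X$ be the normalization of its projective closure. Let $H$ be the pullback of the hyperplane at infinity. After a general linear change of coordinates, $x_1,\dots,x_\delta$ define a finite map from the closure of $Z$ in $\overline X$ to $\mathbb P^\delta$. Let $\rho$ be its degree. All of this is preserved for almost all $\kappa$.

*Step 1: polynomials of degree small compared with $p$.* Apply Proposition (5.3) to the system (3.2b) attached to $u$, obtaining $c\notin P$ and $r$. Since $c$ vanishes on no lc center, Corollary (4.2) gives $0<\varepsilon_1<1$ with $\phi(c^aR_\kappa)=\phi(R_\kappa)$ for $a\le\varepsilon_1p$. As $P_\kappa$ is compatible, we get

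$$\phi(R_\kappa)\subseteq\phi(gR_\kappa)+P_\kappa$$

for every nonzero $g\in\kappa[x_1,\dots,x_\delta]$ with $r\deg g\le\varepsilon_1p$. For these $g$, therefore, $\phi(gR_\kappa)\not\subseteq\mathfrak m$.

*Step 2: arbitrary elements of small degree.* Say that $g\in R_\kappa$ has *degree at most $\nu$* if it is a section of $\mathcal O(\lfloor\nu\rfloor H)$ on $\overline X_\kappa$. Suppose that $g\notin P_\kappa$ has degree at most $\nu$. Its restriction to $Z_\kappa$ has a norm in $\kappa[x_1,\dots,x_\delta]$. This norm is a nonzero polynomial of degree at most $\rho\nu$, and it lies in $gR_\kappa+P_\kappa$. By Step 1,

$$\phi(gR_\kappa)\not\subseteq\mathfrak m\qquad\text{whenever } r\rho\nu\le\varepsilon_1p. \tag{5.1.1}$$

*Step 3: $\phi$ divides degrees by $p$.* This is a gauge estimate in the sense of [Bl], with a constant independent of $p$. Let $\mu_0$ be the maximum of $|\alpha_G(u)|$ over the components $G$ of $H$. By (2.2.1), if $g$ has degree at most an integer $\nu$, then $\phi(g)$ has degree at most $\lceil\nu/p\rceil+\mu_0$.

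The ideal $\phi(gR_\kappa)$ is generated by the elements $\phi(gx^\beta)$ with $0\le\beta_i<p$. So it is generated in degrees at most $\nu/p+\mu_1$, where $\mu_1=n+\mu_0+1$.

If $g\notin P_\kappa$, this ideal is not contained in $P_\kappa$, since it contains $\phi(g^pR_\kappa)=g\phi(R_\kappa)$. By induction, $\phi^{e-1}(gR_\kappa)$ contains an element $g'\notin P_\kappa$ of degree at most $\nu/p^{e-1}+2\mu_1$.

*Step 4: counting.* Put $\varepsilon_2=\varepsilon_1/(2r\rho)$ and $\nu=\lfloor\varepsilon_2q\rfloor$. Discard the finitely many $p$ with $\varepsilon_2p<2\mu_1$. Let $g\in\kappa[x_1,\dots,x_\delta]$ be nonzero of degree at most $\nu$.

The element $g'$ of Step 3 has degree at most $2\varepsilon_2p$, so (5.1.1) applies to it. Hence $\phi^e(gR_\kappa)\supseteq\phi(g'R_\kappa)$ is not contained in $\mathfrak m$. That is, $g\notin I_e$. We conclude that

$$a_e(T)\ \ge\ \binom{\nu+\delta}{\delta}\ \ge\ \frac{\varepsilon_2^{\,\delta}}{\delta!}\,q^\delta .$$

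The constant does not depend on $\kappa$, $\mathfrak m$ or $e$. ∎
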